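# Relative Bi-Log-Concavity and the Rate of Convergence in Cube Root Asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a logarithmic factor, the rate of convergence in the cube root limit theorem of Kim and Pollard (1990). We treat M-estimators with bounded criteria of VC type in any fixed dimension, including Manski's maximum score estimator. Under smoothness conditions on the mean and variance of the criterion, the law of $n^{1/3}(\hat\theta_n-\theta_0)$ differs from its limit by $O(n^{-1/3}(\log n)^{22/3})$, uniformly over convex sets. The exponent $1/3$ cannot be improved.

The proof uses a relative form of the two-sided concavity constraints of Dümbgen et al. (2017) and Laha et al. (2021). It leads to a Gaussian approximation for the difference of two high-dimensional maxima, with no condition on the covariance.

## 1. Introduction

Many estimators maximize a criterion that is discontinuous in the parameter. Early examples are the mode estimator of Chernoff (1964) and the maximum score estimator of Manski (1975). Empirical risk minimization over linear classifiers is another. Kim and Pollard (1990) showed that such estimators converge at rate $n^{1/3}$, and that the limit is the maximizer of a Gaussian field with quadratic drift. Our subject is the Berry–Esseen problem for their theorem: how large is the error of this approximation?

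The closest result is that of Han and Kato (2022). For isotonic regression, where the limit is Chernoff's distribution, they obtained the rate $n^{-1/3}$ up to logarithms by strong approximation of a one-dimensional process. Imaizumi and Otsu (2020) and Belloni et al. (2024) gave Gaussian approximations for maximizers of general empirical processes at slower polynomial rates. Cattaneo et al. (2025) proved continuity of the limiting distribution function. To our knowledge, no bound with the correct exponent is available for a parameter of dimension two or more.

There are two obstacles. First, strong approximation over classes such as balls loses a power of $n$ in dimension two or more (Beck, 1985). Second, the event that the maximizer lies in a given set compares two maxima, and so is not a rectangle. For rectangles, nearly optimal normal approximation without covariance restrictions has recently been obtained by Lopes and Masini (2026) and Chernozhukov et al. (2026), following Gao and Zhang (2026). Approximating our event by a staircase of rectangles takes the square root of their error, which gives at best $n^{-1/6}$.

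We use an idea from shape-constrained inference. Laha et al. (2021, Theorem 3), extending Dümbgen et al. (2017), show that concavity constraints on both $F$ and $1-F$ trap $F''$ between two multiples of $(F')^2$. We impose such constraints on the ratio of a smoothed choice probability to one of its translates. Because they survive Gaussian smoothing, they control the remainder in a Gaussian interpolation for every covariance matrix. Lopes and Masini (2026) and Chernozhukov et al. (2026) also draw on Prékopa's theorem, and we claim no priority for bringing log-concavity into high-dimensional normal approximation.

Section 2 defines the relative constraint. Section 3 states the Gaussian approximation, and Section 4 gives the Berry–Esseen bound, a lower bound and examples. Section 5 lists further problems. The proofs are in Section 6, and the Appendix states the published results (F1)–(F6) that they use.

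We write $|\cdot|$ and $\|\cdot\|_\infty$ for the Euclidean and maximum norms, $\gamma$ for standard Gaussian measure, and $1_A$ for the indicator vector of $A\subset\{1,\dots,d\}$. For functions on $\mathbb R^d$, primes denote derivatives in an arbitrary fixed direction $v$. The positive constants $c,C$ may change from line to line. They are absolute in Sections 2 and 3, and depend on the model in Section 4.

## 2. Definitions, Examples, and First Properties

**Definition 1.** Let $G:\mathbb R^d\to(0,\infty)$ be log-concave. A function $F:\mathbb R^d\to(0,1)$ is *bi-log-concave relative to $G$* if both $GF$ and $G(1-F)$ are log-concave.

**Proposition 1.** *Let $F$ and $G$ be twice continuously differentiable, and put $\ell=-\log G$. Then $F$ is bi-log-concave relative to $G$ if and only if, in every direction,*
$$
-(1-F)\ell''-\frac{(F')^2}{1-F}\ \le\ F''\ \le\ F\ell''+\frac{(F')^2}{F}.\tag{1}
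$$

**Proposition 2.** *Let $f$ be bi-log-concave relative to a bounded function $g$. Let $W$ be a Gaussian vector, possibly degenerate, and put $G=Eg(\cdot+W)$. Then $E(gf)(\cdot+W)/G$ is bi-log-concave relative to $G$.*

**Example 1.** (Distribution functions) For $d=1$ and $G\equiv1$, (1) is the characterization in Theorem 3(iv) of Laha et al. (2021) with $s^*=0$. This is the value of $s^*$ suited to Gaussian smoothing.

**Example 2.** (Logit probabilities) Fix $\beta=1/20$ and put
$$
\pi_j(x)=\frac{e^{\beta x_j}}{\sum_{l=1}^d e^{\beta x_l}},\qquad g_{jk}=\pi_j\pi_k .
$$
If $\|z\|_\infty\le2$, then $f=g_{jk}(\cdot+z)/(2g_{jk})$ takes values in $[1/3,3/4]$ and is bi-log-concave relative to $g_{jk}$.

To see this, let $U=-\log g_{jk}$. Then $|U'|\le4\beta\|v\|_\infty$ and $U''=2\beta^2\operatorname{Var}_{\pi}(v)\ge0$. The first bound gives the range of $f$, since $e^{8\beta}<3/2$. The second shows that $g_{jk}$ and $g_{jk}f$ are log-concave. From $\pi(x+z)\le e^{4\beta}\pi(x)$ we get $U''(x+z)\le e^{4\beta}U''(x)$. Hence
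$$
(\log(1-f))''\le-\frac{f''}{1-f}\le-\frac{f}{1-f}(\log f)''\le3(e^{4\beta}-1)U''\le U'',
$$
so $g_{jk}(1-f)$ is log-concave.

## 3. Main Theoretical Results

The first result bounds a second derivative throughout a cube by a quadratic form evaluated at its center.

**Theorem 3.** *Let $W$ be any Gaussian vector in $\mathbb R^d$, and let $G=Eg_{jk}(\cdot+W)$. Then for every $x$ and every direction,*
$$
\sup_{\|z\|_\infty\le2}|G''(x+z)|\le6\Big(\frac{2(G')^2}{G}-G''\Big)(x).
$$

The second result bounds the trace of this form, relative to $G$ itself. It plays the part that the bound on the Csörgő–Révész constant plays in Laha et al. (2021).

**Theorem 4.** *Let $K\subset\mathbb R^m$ be an intersection of at most $m$ closed half-spaces, with $p=\gamma(K)>0$. Then*
$$
\frac2p\Big|\int_K w\,d\gamma\Big|^2+\int_K(m-|w|^2)\,d\gamma\le Cp\log^4(3m/p).
$$

Now let $\xi_1,\dots,\xi_n$ be independent centered vectors in $\mathbb R^d$ with $\|\xi_i\|_\infty\le\delta$. Put $S=\sum_i\xi_i$ and $\Sigma=\operatorname{Cov}(S)$, and let $Z\sim N(0,\Sigma)$. For a nonempty proper subset $A$ of $\{1,\dots,d\}$, define
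$$
D_A(x)=\max_{j\in A}x_j-\max_{k\notin A}x_k .
$$

**Theorem 5.** *Let $0<\eta\le1/2$ and $\Delta=C\delta\log^5(dn/\eta)$. For all $A$, $y\in\mathbb R^d$ and $r\in\mathbb R$,*
$$
P\{D_A(y+Z)>r+\Delta\}-C\eta\le P\{D_A(y+S)\ge r\}\le P\{D_A(y+Z)\ge r-\Delta\}+C\eta .
$$

No variance is required to be bounded below. This matters in Section 4, where neighboring coordinates are almost equal. When the coordinates are separated, the theorem gives a total variation bound.

**Corollary 6.** *Suppose $\operatorname{Var}Z_j\le a^2$ and $\operatorname{Var}(Z_j-Z_k)\ge b^2>0$ for $j\ne k$. Let $J_S$ and $J_Z$ be maximizing indices of $y+S$ and $y+Z$. Then*
$$
\max_A|P(J_S\in A)-P(J_Z\in A)|\le C\delta ab^{-2}\log^{11/2}(dn).
$$

## 4. Berry–Esseen bounds for cube root estimators

### 4.1. Conditions and results

Let $X_1,\dots,X_n$ be i.i.d. with law $P$ and empirical measure $P_n$. Let $\Theta\subset\mathbb R^q$ be closed, let $m_\theta(x)$ be jointly measurable, and put $M(\theta)=Pm_\theta$. We consider any estimator satisfying
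$$
P_nm_{\hat\theta_n}\ge\sup_{\theta\in\Theta}P_nm_\theta-\frac{\log n}{n}.
$$
The following conditions are quantitative counterparts of those of Kim and Pollard.

**(A1)** The class $\{m_\theta\}$ is uniformly bounded and of VC type. That is, its $L^2(Q)$ covering numbers at radius $\varepsilon\le1$ are at most $C\varepsilon^{-C}$ for all probability measures $Q$.

**(A2)** There is an interior point $\theta_0$ with $\sup_{|\theta-\theta_0|\ge\varepsilon}M(\theta)<M(\theta_0)$ for every $\varepsilon>0$. For a positive definite matrix $V$,
$$
M(\theta_0+u)=M(\theta_0)-\tfrac12u^TVu+O(|u|^3).
$$

**(A3)** There is a norm $N$ on $\mathbb R^q$ such that, for all small $\varepsilon$, the function
$$
e(u,v)=\operatorname{Var}_P(m_{\theta_0+u}-m_{\theta_0+v})-N(u-v)
$$
is $C\varepsilon$-Lipschitz in $u$ on $\{|u|,|v|\le\varepsilon\}$.

Let $\mathbb B$ be the continuous centered Gaussian field with $\mathbb B(0)=0$ and $\operatorname{Var}(\mathbb B(s)-\mathbb B(s'))=N(s-s')$. It exists because, by (A3), its covariance is a limit of covariances. Put
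$$
\hat s=\operatorname*{argmax}_{s\in\mathbb R^q}\{\mathbb B(s)-\tfrac12s^TVs\}.
$$
This maximizer is almost surely unique (Kim and Pollard, 1990, Lemma 2.6). With the supremum taken over convex Borel sets, define
$$
\rho_n=\sup_A\big|P\{n^{1/3}(\hat\theta_n-\theta_0)\in A\}-P(\hat s\in A)\big|.
$$

**Theorem 7.** *Under (A1)–(A3), for all $n\ge2$,*
$$
\rho_n\le Cn^{-1/3}(\log n)^{22/3}.
$$

**Proposition 8.** *For every $q\ge1$ there is a maximum score model satisfying (A1)–(A3), with an exact maximizer $\hat\theta_n$, for which $\limsup_n n^{1/3}\rho_n>0$.*

### 4.2. Examples

In both examples (A1) is standard, and we assume that $\theta_0$ is a well-separated interior maximizer with $V$ positive definite. The function $M$ is Lipschitz near $\theta_0$, so (A3) may be checked with second moments in place of variances.

**Example 3.** (Maximum score) Let $X=(Y,U,T)$, where $Y\in\mathbb R$ and $T\in\mathbb R^q$ are bounded and $U$ has conditional density $f(u\mid t)$. Take
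$$
m_\theta=Y1\{U\le\theta^TT\}.
$$
For $Y=\pm1$ this is Manski's estimator with one coefficient normalized. Put $a_i(u,t)=E(Y^i\mid u,t)f(u\mid t)$. Suppose that $a_1$, $\partial_ua_1$ and $a_2$ are bounded and Lipschitz in $u$, uniformly in $t$, on a strip around $u=\theta_0^Tt$. Suppose also that
$$
N(v)=E\{a_2(\theta_0^TT,T)\,|v^TT|\}>0\quad\text{for }v\ne0.
$$
Taylor expansion gives (A2). The difference $P(m_\theta-m_{\theta'})^2-N(\theta-\theta')$ is the expected integral of $a_2(\cdot,T)-a_2(\theta_0^TT,T)$ over the interval with endpoints $\theta^TT$ and $\theta'^TT$. The integrand is $O(\varepsilon)$, which gives (A3).

**Example 4.** (Multivariate mode) Let $m_\theta(x)=1\{|x-\theta|\le1\}$. Suppose $P$ has a density $f$ that is positive, with Lipschitz gradient, near the unit sphere around $\theta_0$. Then $M$ has a Lipschitz Hessian near $\theta_0$, which gives (A2).

In polar coordinates around $\theta_0$, the ball centered at $\theta_0+u$ has a radial function $\varrho(u,\omega)$ with $\nabla_u\varrho=\omega+O(|u|)$. For $|u|,|v|\le\varepsilon$, the $u$-gradient of $P(m_{\theta_0+u}-m_{\theta_0+v})^2$ is therefore almost everywhere
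$$
\int_{|\omega|=1}\operatorname{sgn}\{\varrho(u,\omega)-\varrho(v,\omega)\}\,f(\theta_0+\omega)\,\omega\,d\omega+O(\varepsilon).
$$
The sign equals that of $(u-v)^T\omega$ outside a set of measure $O(\varepsilon)$. Thus (A3) holds with $N(v)=\int f(\theta_0+\omega)|v^T\omega|\,d\omega$.

## 5. Summary and further problems

The results are:

- a Gaussian approximation for a difference of maxima, with error equal to the size of one summand times a logarithmic factor;
- the optimal exponent $1/3$ in the Berry–Esseen problem for cube root estimators, in every fixed dimension.

Several questions remain.

- The powers of the logarithms in Theorems 4, 5 and 7 are unlikely to be sharp. Is $\rho_n=O(n^{-1/3})$?
- Our conditions exclude unbounded criteria and estimated nuisance parameters, such as the width in the shorth. Does the same rate hold in those cases?
- What is the best accuracy attainable when $V$ and $N$ must be estimated?

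## 6. Proofs

**Proof of Propositions 1 and 2:** The inequalities (1) are rearrangements of $(\log(1-F))''\le\ell''$ and $(\log F)''\le\ell''$. For Proposition 2, write $W$ as an affine image of a standard Gaussian vector and apply (F1) to $g$, $gf$ and $g(1-f)$. $\square$

**Proof of Theorem 3:** Let $\ell=-\log G$, which is convex by (F1), and fix $\|z\|_\infty\le2$. By Example 2 and Proposition 2, the function $F=G(\cdot+z)/(2G)$ takes values in $[1/3,3/4]$ and satisfies (1). The left inequality in (1) gives
$$
\begin{aligned}
\ell''(x+z)=\big(\ell''-(\log F)''\big)(x)
&\le\Big(\frac{\ell''}{F}+\frac{((\log F)')^2}{1-F}\Big)(x)\\
&\le3\ell''(x)+4\{\ell'(x+z)-\ell'(x)\}^2 .
\end{aligned}\tag{2}
$$
Differentiation under the integral shows that $\ell''$ is a weighted mean of $U''$ minus a weighted variance of $U'$. Hence $\ell''\le2\beta^2\|v\|_\infty^2$. In particular $z^T(\nabla^2\ell)z\le1/50$ everywhere, and $\mu=\sup_{\|z\|_\infty\le2}\ell''(x+z)$ is finite. The Cauchy–Schwarz inequality for $\nabla^2\ell$ yields
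$$
\{\ell'(x+z)-\ell'(x)\}^2=\Big(\int_0^1z^T\nabla^2\ell(x+uz)\,v\,du\Big)^2\le\frac{\mu}{50}.
$$
Taking the supremum in (2) gives $\mu\le4\ell''(x)$. Finally, $G''=G\{(\ell')^2-\ell''\}$ and $G(x+z)\le\frac32G(x)$, so
$$
|G''(x+z)|\le6G(x)\{\ell'(x)^2+\ell''(x)\}.
$$
This is the stated bound. $\square$

**Proof of Theorem 4:** Put $\lambda=\log(3m/p)>1$. By (F2), the first term is at most $4p\lambda$.

The function $\psi(a)=\log\gamma(aK)$ is concave on $(0,\infty)$ by (F1), and the second term equals $p\psi'(1)$. Let $a_0=1+1/\lambda$. Concavity gives $\psi'(1)\le-(\lambda+1)\psi(1/a_0)$, so it suffices to prove
$$
\gamma(K/a_0)\ge e^{-C\lambda^3}.\tag{3}
$$

*Step 1: projections land on faces of small codimension.* Here we use Stein's identity to count active constraints, as in Meyer and Woodroofe (2000) and Bellec and Zhang (2021).

Let $\Pi$ be the Euclidean projection onto $K$, and let $u(x)=x-\Pi x$. Consider the face containing $\Pi x$ in its relative interior. Let $H(x)$ be its normal space and $\nu(x)=\dim H(x)$. The map $u$ is Lipschitz and piecewise affine, with $u(x)\in H(x)$ and $\operatorname{div}u=\nu$ almost everywhere. There are at most $m^i$ faces of codimension $i$.

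Let $w\sim\gamma$ and $1\le a\le2$. Evaluate $u,H,\nu$ at $aw$, and write $P_H$ for the orthogonal projection onto $H$. Summing over faces gives
$$
E\exp\{\tfrac14|P_Hw|^2-\nu\log(3m)\}\le\sum_{i\ge0}(\sqrt2/3)^i\le2 .
$$
By Jensen's inequality, $E|P_Hw|^2\le4\lambda E\nu+3$.

Put $\vartheta(a)=E|u|^2$. Gaussian integration by parts gives $E\langle w,u\rangle=aE\nu$. Since $\nabla|u|^2=2u$ and $u\in H$, we obtain
$$
\frac{d\vartheta}{da}=2aE\nu,\qquad(E\nu)^2\le\vartheta\,(4\lambda E\nu+3).
$$
Hence $E\nu\le7\lambda(\vartheta+1)$ and $d\vartheta/da\le28\lambda(\vartheta+1)$. By (F2), $\vartheta(1)\le2\lambda$. Gronwall's inequality now shows that, at $a=a_0$,
$$
E|u|^2\le C\lambda,\qquad E\nu\le C\lambda^2,\qquad E|P_Hw|^2\le C\lambda^3 .
$$

*Step 2: one such face is large.* The point $w^*=w-u/a_0$ lies on the corresponding face of $K/a_0$. By Markov's inequality, with probability at least $1/2$ we have
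$$
\nu\le C\lambda^2,\qquad|P_Hw^*|^2\le C\lambda^3,\qquad|w|^2\le8m .
$$
At most $e^{C\lambda^3}$ faces have codimension at most $C\lambda^2$. So one of them occurs, together with this event, with probability at least $e^{-C\lambda^3}$.

On that face $H$, $\nu$ and $b=P_Hw^*$ are constant, and $P_{H^\perp}w^*=P_{H^\perp}w$. Therefore
$$
K_0=\{x\in H^\perp:\ x+b\in K/a_0\}
$$
has Gaussian measure at least $e^{-C\lambda^3}$ in $H^\perp$, while $\nu\le C\lambda^2$ and $|b|^2\le C\lambda^3$.

*Step 3: thickening the face.* The set $K\cap\{|w|^2\le2m/p\}$ has measure at least $p/2$, so its width in every direction is at least $p$. By (F3) it contains a ball of radius $p/(2m)$. Thus $K/a_0$ contains a ball of radius $e^{-2\lambda}$ with center $x_0$ satisfying $|x_0|\le e^\lambda$.

Let $\varepsilon=e^{-3\lambda}$. By convexity, $K/a_0$ contains the product of $(1-\varepsilon)K_0+\varepsilon P_{H^\perp}x_0$ with the ball in $H$ of radius $e^{-5\lambda}$ around $(1-\varepsilon)b+\varepsilon P_Hx_0$.

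The affine map in the first factor has Jacobian at least $1/2$ and increases squared norms by at most $\varepsilon|x_0|^2\le1$. So this factor has at least a quarter of the measure of $K_0$. The second factor contains a cube of side $e^{-6\lambda}$, so its measure is at least
$$
(e^{-6\lambda}/\sqrt{2\pi})^{\nu}\,e^{-(|b|+2)^2/2}\ge e^{-C\lambda^3}.
$$
This proves (3). $\square$

**Proof of Theorem 5:** By scaling, shifting $y$, and exchanging $A$ with its complement, it suffices to prove the right inequality for $\delta=1$ and $r=0$. Put $L=\log(dn/\eta)$ and $g=\sum_{j\in A}\pi_j$. Sums over $j,k$ in this proof range over $j\in A$, $k\notin A$. With $e_j$ the coordinate vectors,
$$
\nabla g=\beta\sum_{j,k}g_{jk}\,(e_j-e_k).\tag{4}
$$
We use the Slepian–Stein interpolation of Chernozhukov et al. (2013), and define
$$
\Psi(t,r)=Eg\big(y+r1_A+\sqrt{1-t}\,S+\sqrt t\,Z\big),
$$
with $S$ and $Z$ independent. We will bound $|\partial_t\Psi|$ in terms of $\partial_r\Psi$.

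Fix $0<t<1$ and put
$$
G=Eg(\cdot+\sqrt tZ),\qquad G_{jk}=Eg_{jk}(\cdot+\sqrt tZ),\qquad Y=y+r1_A+\sqrt{1-t}\,S.
$$
By (4), $\partial_r\Psi=\beta\sum_{j,k}EG_{jk}(Y)$. Also,
$$
\partial_t\Psi=\tfrac12E\operatorname{tr}\{\Sigma\nabla^2G(Y)\}-\frac{E\,S^T\nabla G(Y)}{2\sqrt{1-t}} .
$$
Let $\tilde\xi_i$ be independent copies of the summands. In the $i$th term of the last expectation, replace $\xi_i$ by $\tilde\xi_i$ and expand around $Y-\sqrt{1-t}\,\xi_i$. This gives
$$
\partial_t\Psi=\frac12\sum_i\int_0^1E\,\tilde\xi_i^T\{\nabla^2G(Y)-\nabla^2G(Y+z_{iu})\}\tilde\xi_i\,du,
$$
where $z_{iu}=\sqrt{1-t}\,(u\tilde\xi_i-\xi_i)$ satisfies $\|z_{iu}\|_\infty\le2$. By (4),
$$
\nabla^2G(Y+z)-\nabla^2G(Y)=\beta\sum_{j,k}(z_j-z_k)\int_0^1\nabla^2G_{jk}(Y+az)\,da .
$$
Apply Theorem 3 in the direction $\tilde\xi_i$, which is independent of $Y$, and sum over $i$. We get
$$
|\partial_t\Psi|\le12\beta\sum_{j,k}E\,\mathcal C_{jk}(Y),\qquad
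\mathcal C_{jk}=\frac{2\nabla G_{jk}^T\Sigma\nabla G_{jk}}{G_{jk}}-\operatorname{tr}(\Sigma\nabla^2G_{jk}).\tag{5}
$$

Let $m=2d$ and choose a $d\times m$ matrix $Q$ with $QQ^T=t\Sigma$. For fixed $x$, put $f(w)=g_{jk}(x+Qw)$. Gaussian integration by parts gives
$$
t\,\mathcal C_{jk}(x)=\frac{2|\int wf\,d\gamma|^2}{\int f\,d\gamma}+\int(m-|w|^2)f\,d\gamma .
$$
Now $\pi_j(x)$ is the probability that $j$ maximizes $\beta x_l+\varepsilon_l$ over $l$, for independent standard Gumbel variables $\varepsilon_l$. Using two independent Gumbel vectors, we can write $f(w)=P(w\in K)$ for a random polyhedron $K$ with at most $m$ constraints. Its measure $p=\gamma(K)$ has mean $G_{jk}(x)$.

The Cauchy–Schwarz inequality and Theorem 4 give
$$
t\,\mathcal C_{jk}(x)\le CE\{p\log^4(3m/p)\}\le CL^4\{G_{jk}(x)+e^{-4L}\},
$$
where the last step treats $p\ge e^{-4L}$ and $p<e^{-4L}$ separately. Since $d\le e^L$, (5) becomes
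$$
|\partial_t\Psi|\le\frac{C_0L^4}{t}\,(\partial_r\Psi+e^{-2L}).
$$
Integrate along the curve $r(t)=r_0+C_0L^4\log(nt)$, $1/n\le t\le1$. As $\Psi$ increases in $r$, we obtain
$$
\Psi(1/n,r_0)\le\Psi(1,r_0+C_0L^5)+C\eta .\tag{6}
$$

It remains to remove the smoothing. We have $g\ge1-\eta$ on $\{D_A\ge L/\beta\}$ and $g\le\eta$ on $\{D_A\le-L/\beta\}$. Since $\|S\|_\infty\le n$ and $\operatorname{Var}Z_j\le n$, with probability at least $1-\eta$,
$$
\|\sqrt{1-1/n}\,S+n^{-1/2}Z-S\|_\infty\le1+C\sqrt L .
$$
Take $r_0$ to be a sufficiently large multiple of $L$. Then the left side of (6) is at least $P\{D_A(y+S)\ge0\}-2\eta$. The right side is at most $P\{D_A(y+Z)\ge-CL^5\}+C\eta$. $\square$

**Proof of Corollary 6:** First let $\Sigma$ be nonsingular. Put $p_j(y)=P(J_Z=j)$ and $w_{jk}=-\partial p_j/\partial y_k$ for $j\ne k$. These quantities are nonnegative and symmetric, and $\partial p_j/\partial y_j=\sum_{k\ne j}w_{jk}$. Gaussian integration by parts gives
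$$
\sum_{j<k}w_{jk}\operatorname{Var}(Z_j-Z_k)=EZ_{J_Z}\le a\sqrt{2\log d}.
$$
The density of $D_A(y+Z)$ at $r$ is $\sum_{j\in A,k\notin A}w_{jk}(y-r1_A)$, so it is at most $ab^{-2}\sqrt{2\log d}$. This bound extends to singular $\Sigma$ by weak convergence.

Apply Theorem 5 with $\eta=1/(2n)$ to $A$ and to its complement. The term $C\eta$ is absorbed because $b\le2a$ and $b\le2\delta\sqrt n$. $\square$

**Proof of Theorem 7:** We may assume that $\theta_0=0$ and that $n$ is large. Put
$$
h=n^{-1/3},\qquad L=\log n,\qquad R=C_1L^{1/3},\qquad\Lambda=L^{2/3},
$$
where $C_1$ is large. Let $s_1,\dots,s_d$ be the points of $n^{-2}\mathbb Z^q$ of norm at most $R+1$, so that $\log d\le CL$. Put $y_j=-\frac12s_j^TVs_j$ and $d_{jk}=|s_j-s_k|$.

Throughout, $A$ is a convex Borel set or the complement of one, other than $\emptyset$ and $\mathbb R^q$. It suffices to bound $P(\hat\theta_n/h\in A)-P(\hat s\in A)$ from above.

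*Step 1: localization and discretization.* Apply (F6) to the differences $m_\theta-m_{\theta'}$, at dyadic levels of the variance. With probability at least $1-1/n$, for all $\theta,\theta'$,
$$
|(P_n-P)(m_\theta-m_{\theta'})|\le C\sqrt{\operatorname{Var}_P(m_\theta-m_{\theta'})L/n}+CL/n .\tag{7}
$$
On this event, (A2) first places $\hat\theta_n$ in a small fixed neighborhood of $0$. There, (A2), (A3) and (7) give
$$
c|\hat\theta_n|^2\le C\sqrt{|\hat\theta_n|L/n}+CL/n,
$$
so $|\hat\theta_n/h|\le R$. Define
$$
S(s)=n^{2/3}(P_n-P)(m_{hs}-m_0).
$$
This is a sum of independent centered terms bounded by $Ch$. For $|s|\le R+1$, (A2) gives
$$
n^{2/3}P_n(m_{hs}-m_0)=S(s)-\tfrac12s^TVs+O(hL).
$$
Using (7) once more, we conclude:

(a) With probability at least $1-1/n$, the grid point nearest to $\hat\theta_n/h$ is within $h$ of it, and maximizes $y_j+S(s_j)$ to within $ChL$.

The supremum of $|\mathbb B|$ on the unit ball has a Gaussian tail. Scaling over dyadic shells gives $P(|\hat s|>R)\le Ce^{-cR^3}\le1/n$. Scaling, stationarity of increments and a union bound over the grid then give:

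(b) With probability at least $1-C/n$, the grid point nearest to $\hat s$ is within $h$ of it, and maximizes $y_j+\mathbb B(s_j)$ to within $C\sqrt L/n$.

*Step 2: the limit puts little mass near a convex boundary.* We show that for all $\varepsilon>0$,
$$
P\{\operatorname{dist}(\hat s,\partial A)\le\varepsilon\}\le C\Lambda\varepsilon+C/n .\tag{8}
$$
The combination of shift equivariance and change of measure used here appears in Cattaneo et al. (2025).

By (F5), $N(s)=\int|s^T\omega|\,\mu(d\omega)$ for a finite measure $\mu$ on the unit sphere. The matrix $\Omega=\int\omega\omega^T\,d\mu$ is invertible because $N$ is a norm. We can realize $\mathbb B(s)$ as the white noise measure, with control $\mu(d\omega)\,du$, of the set of $(\omega,u)$ with $u$ between $0$ and $s^T\omega$.

For $|z|\le1/\Lambda$, let $\zeta$ be the white noise integral of
$$
(\omega^T\Omega^{-1}Vz)\operatorname{sgn}(u)\,1\{|u|\le R+1\}.
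$$
Then $\operatorname{Cov}(\mathbb B(s),\zeta)=s^TVz$ for $|s|\le R+1$. Also $\operatorname{Var}\zeta\le CR/\Lambda^2\le C/L$, so $P(\zeta<-C)\le1/n$ for a suitable $C$.

By stationarity of increments, adding the drift $s^TVz$ changes the law of the maximizer to that of $\hat s+z$. Restricting either maximization to $|s|\le R+1$ changes its law by at most $1/n$. Hence (F4) gives, for every Borel set $B$,
$$
P(\hat s\in B)\le CP(\hat s+z\in B)+C/n .
$$
Average over $z$ uniform on the ball of radius $1/\Lambda$. The $\varepsilon$-neighborhood of a convex boundary occupies at most a fraction $C\Lambda\varepsilon$ of any ball of this radius. This proves (8).

*Step 3: Gaussian interpolation and near ties.* Let $\mathbb B_n$ be a centered Gaussian field with the covariance of $S(\cdot)$. Let $\varepsilon_j\sim N(0,n^{-2})$, and take $\mathbb B$, $\mathbb B_n$ and all $\varepsilon_j$ independent. For $0\le t\le1$, set
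$$
Z_t=\sqrt{1-t}\,\mathbb B+\sqrt t\,\mathbb B_n,\qquad Y^t_j=y_j+Z_t(s_j)+\varepsilon_j .
$$
The added noise makes $Y^t$ nondegenerate, and $\max_j|\varepsilon_j|\le C\sqrt L/n$ with probability at least $1-1/n$. Let $\sigma_t$ be the grid point that maximizes $Y^t$. We have
$$
\operatorname{Var}(Z_t(s)-Z_t(s'))=N(s-s')+te_n(s,s'),\qquad e_n(s,s')=h^{-1}e(hs,hs').
$$
The function $e_n$ is symmetric and vanishes on the diagonal. By (A3), it is $O(hR)$-Lipschitz on balls of radius $O(R)$ around the origin. All bounds below are uniform in $t$, which we often suppress.

Put $\eta_n=1/(dn^2)$ and
$$
p_j(a)=P\{Y_k-Y_j\le a\,d_{jk}\text{ for all }k\},\qquad p_j=p_j(0)=P(\sigma_t=s_j).
$$
We claim that
$$
p_j(a+b)\le(1+C\Lambda b)\,p_j(a)+\eta_n\qquad(a\in\mathbb R,\ 0\le b\le1/\Lambda).\tag{9}
$$

Let $\bar N(z)$ be the average of $N(z-u)$ over $|u|\le C_2R$. Let $\zeta$ be the average of $2\{Z_t(s_j+u)-Z_t(s_j)\}$ over the same ball. For $z=s_k-s_j$,
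$$
\operatorname{Cov}(Y_k-Y_j,\zeta)=N(z)-\{\bar N(z)-\bar N(0)\}+O(hR|z|).
$$
The function $\bar N$ is even. Since $\nabla N$ is bounded, $\nabla\bar N$ is Lipschitz with constant $C/(C_2R)$. For large $C_2$ it follows that $\bar N(z)-\bar N(0)\le N(z)/2$ whenever $|z|\le2R+2$. After multiplying $\zeta$ by a constant, we therefore have
$$
\operatorname{Cov}(Y_k-Y_j,\zeta)\ge d_{jk}\quad\text{for all }k,\qquad\operatorname{Var}\zeta\le CR .
$$
By (F4),
$$
p_j(a+b)\le E\big[e^{-b\zeta-b^2\operatorname{Var}\zeta/2}\,1\{Y_k-Y_j\le a\,d_{jk}\text{ for all }k\}\big].
$$
The part where $-\zeta\le C_3\Lambda$ is at most $e^{C_3\Lambda b}p_j(a)$. The rest is at most $P(-\zeta+b\operatorname{Var}\zeta>C_3\Lambda)$. This is at most $\eta_n$ for large $C_3$, since $\Lambda^2/R$ is of order $L$. Thus (9) holds.

For $a,\Delta>0$, it follows that
$$
\begin{aligned}
&P\{\sigma_t=s_j,\text{ and }Y_k>Y_j-\Delta\text{ for some }k\text{ with }d_{jk}\ge a\}\\
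&\qquad\le p_j-p_j(-\Delta/a)\le C\min(1,\Lambda\Delta/a)\,p_j+\eta_n .
\end{aligned}\tag{10}
$$
Use (b), and sum (10) over $j$ with $t=0$, $a=h$ and $\Delta=C\sqrt L/n$. This gives
$$
P(|\sigma_0-\hat s|>2h)\le Ch .\tag{11}
$$

*Step 4: the law of $\sigma_t$ moves slowly.* Dots denote derivatives in $t$. We construct numbers $f_{jk}=-f_{kj}$ such that
$$
\dot p_j=\sum_{k\ne j}f_{jk},\qquad\sum_{k\ne j}d_{jk}|f_{jk}|\le Cv_n(p_j+\eta_n),\qquad v_n=hL^{5/3}.\tag{12}
$$
Let $r_{jk}=\operatorname{Var}(Y_j-Y_k)$. It is the sum of a metric comparable to $d_{jk}$ and the perturbation $te_n(s_j,s_k)$. The vector $(Y_k-Y_j)_{k\ne j}$ has covariance $\Gamma^j_{kl}=(r_{jk}+r_{jl}-r_{kl})/2$, so
$$
|\Gamma^j_{kl}|\le C\min(d_{jk},d_{jl}),\qquad|\dot\Gamma^j_{kl}|\le ChR\min(d_{jk},d_{jl}).\tag{13}
$$

For distinct $j,k,l$, the Gram determinant $\mathcal D_{jkl}=r_{jk}r_{jl}-(\Gamma^j_{kl})^2$ is symmetric in its indices. Label them so that $r_{jk}\le r_{jl}\le r_{kl}$. The triangle inequality and the Lipschitz bound on $e_n$ give $-ChR\,r_{jk}\le\Gamma^j_{kl}\le r_{jk}/2$. Hence
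$$
\mathcal D_{jkl}\ge\tfrac34r_{jk}r_{jl}\ge c\,d_{\min}d_{\max},\tag{14}
$$
where $d_{\min}$ and $d_{\max}$ are the smallest and largest of $d_{jk},d_{jl},d_{kl}$.

Fix $j$. Write $\Gamma=\Gamma^j$ and $b_k=y_j-y_k$, so that $|b_k|\le C\Lambda$. Let $\Phi$ and $\phi$ be the distribution function and density of $N(0,\Gamma)$. Then $p_j=\Phi(b)$. Put
$$
w_{jk}=\partial_k\Phi(b),\qquad w_{jkl}=\partial_k\partial_l\Phi(b)\quad(k\ne l).
$$
Each is the density of a tie among the indicated coordinates of $Y$, times the conditional probability that the tied value is the maximum. So each is nonnegative and symmetric in its indices.

We bound these quantities by the normal cone argument of Nazarov (2003), extended to lower-dimensional faces by Fang et al. (2023). Let $\tau=c/\Lambda$. For a set $I$ of one or two indices different from $j$, define
$$
\mathcal R_I=\{x+\Gamma\lambda:\ x\le b,\ x_I=b_I,\ \lambda_I\in(0,\tau)^I,\ \lambda_{I^c}=0\}.
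$$
These sets are disjoint. Indeed, $x+\Gamma\lambda=\tilde x+\Gamma\tilde\lambda$ implies
$$
(\lambda-\tilde\lambda)^T\Gamma(\lambda-\tilde\lambda)=\lambda^T(\tilde x-b)+\tilde\lambda^T(x-b)\le0,
$$
and hence $\lambda=\tilde\lambda$. The parametrization of $\mathcal R_I$ has Jacobian $\det\Gamma_{II}$, and
$$
\phi(x+\Gamma\lambda)=\phi(x)\,e^{-\lambda^Tb-\lambda^T\Gamma\lambda/2}\ge c\,\phi(x).
$$
If the constant in $\tau$ is small, (13) shows that every $\mathcal R_I$ lies in $\{x:x_k\le b_k+d_{jk}/\Lambda\text{ for all }k\}$. This set has probability $p_j(1/\Lambda)$. By (9),
$$
\sum_kr_{jk}w_{jk}\le C\Lambda(p_j+\eta_n),\qquad\sum_{k\ne l}\mathcal D_{jkl}w_{jkl}\le C\Lambda^2(p_j+\eta_n).\tag{15}
$$

Next, $\dot p_j=\frac12\sum_{k,l}\dot\Gamma_{kl}\,\partial_k\partial_l\Phi(b)$, by the heat equation for Gaussian densities. Conditioning on the $k$th coordinate gives
$$
\sum_l\Gamma_{kl}\,\partial_k\partial_l\Phi(b)=-b_k\,\partial_k\Phi(b).
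$$
Use this identity to eliminate $\partial_k^2\Phi$. We obtain $\dot p_j=\sum_kf_{jk}$, where
$$
2f_{jk}=-\frac{\dot r_{jk}}{r_{jk}}(y_j-y_k)w_{jk}+\sum_{l\ne j,k}c_{jkl}w_{jkl},\qquad
c_{jkl}=\dot\Gamma^j_{kl}-\frac{\dot r_{jk}}{r_{jk}}\Gamma^j_{kl}.
$$
Since $\Gamma^j_{kl}+\Gamma^k_{jl}=r_{jk}$, we have $c_{jkl}=-c_{kjl}$, and so $f_{jk}=-f_{kj}$.

We have $|\dot r_{jk}|/r_{jk}\le ChR$. Applying (13) to both $c_{jkl}$ and $c_{kjl}$ gives $|c_{jkl}|\le ChR\,d_{\min}$. By (14), $d_{jk}|c_{jkl}|\le ChR\,\mathcal D_{jkl}$. Now (15) yields (12), because $hR\Lambda^2\le Cv_n$.

*Step 5: comparison of the Gaussian maximizers.* Let
$$
\kappa=\sup_{t,A}|P(\sigma_t\in A)-P(\hat s\in A)|,\qquad
\chi_\varepsilon(s)=\min\{1,\varepsilon/\operatorname{dist}(s,\partial A)\}.
$$
A closed neighborhood $\{\operatorname{dist}(\cdot,\partial A)\le\varepsilon\}$ is a difference of two nested convex sets. So (8) holds for $\sigma_t$ with $2\kappa$ added. Integrating over the levels of $\chi_\varepsilon$ gives, for $\varepsilon\ge1/n$,
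$$
E\chi_\varepsilon(\sigma_t)\le C\Lambda L\varepsilon+2\kappa .\tag{16}
$$
Let $\varphi=(1-\operatorname{dist}(\cdot,A)/\varepsilon)_+$. It satisfies $|\varphi(s)-\varphi(s')|\le2\varepsilon^{-1}\chi_\varepsilon(s)|s-s'|$. By (12) and (16),
$$
\Big|\frac{d}{dt}E\varphi(\sigma_t)\Big|=\frac12\Big|\sum_{j\ne k}\{\varphi(s_j)-\varphi(s_k)\}f_{jk}\Big|\le Cv_n\Lambda L+C_4\frac{v_n}{\varepsilon}\kappa .
$$
Choose $\varepsilon=2C_4v_n$. By (8) and (11), $E\varphi(\sigma_0)\le P(\hat s\in A)+C\Lambda v_n$. Thus
$$
P(\sigma_t\in A)\le P(\hat s\in A)+Cv_n\Lambda L+\kappa/2 .
$$
Our class of sets is closed under complements, so
$$
\kappa\le Cv_n\Lambda L=ChL^{10/3}.\tag{17}
$$

*Step 6: conclusion.* Let $A_1=\{j:\operatorname{dist}(s_j,A)\le h\}$. Apply (a) and Theorem 5 with $\delta=Ch$ and $\eta=1/n$. With $\Delta=ChL^5$, we get
$$
P(\hat\theta_n/h\in A)\le P\Big\{\max_{k\in A_1}Y^1_k>\max_kY^1_k-\Delta\Big\}+C/n .
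$$
If $A_1$ is empty or is the whole grid, this holds without Theorem 5.

On the event on the right there are two possibilities. Either $\operatorname{dist}(\sigma_1,A)\le2h$, or the event in (10) occurs for some $j$ with $t=1$ and $a=\operatorname{dist}(s_j,\partial A)/2$. Summing (10) over $j$, and then using (16) and (17), gives
$$
\begin{aligned}
P(\hat\theta_n/h\in A)&\le P(\sigma_1\in A)+CE\chi_{\Lambda\Delta}(\sigma_1)+C/n\\
&\le P(\hat s\in A)+C\kappa+C\Lambda^2L\Delta\\
&\le P(\hat s\in A)+ChL^{22/3}.\qquad\square
\end{aligned}
$$

**Proof of Proposition 8:** In Example 3, let $T$ be uniform on the coordinate vectors. Let $U$ be independent of $T$ and uniform on $[-1/4,1/4]$, and let $Y=\pm1$ satisfy $E(Y\mid U,T)=-U$. Take $\Theta=[-1/4,1/4]^q$.

Form a second model by applying the increasing map $u\mapsto u+u^2$ to $U$ and to each coordinate of $\Theta$. Both models satisfy (A1)–(A3) with
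$$
\theta_0=0,\qquad V=(2/q)I,\qquad N(v)=(2/q)\textstyle\sum_i|v_i|.
$$
They therefore have the same limit $\hat s$. Its first coordinate $\hat s_1$ is a multiple of a Chernoff variable, which has a positive continuous density (Groeneboom, 1989).

The criterion separates over coordinates, and in each model we choose the coordinatewise smallest maximizer. The two estimators correspond under the map above. With $h=n^{-1/3}$, the event $\{\hat\theta_{n,1}\le h\}$ in the first model thus has the same probability as $\{\hat\theta_{n,1}\le h+h^2\}$ in the second. Hence the two values of $\rho_n$ sum to at least $P(1<\hat s_1\le1+h)\ge ch$. One of the two models has the stated property. $\square$

## 7. Appendix: quoted results

**(F1)** (Prékopa, 1973) Marginals of log-concave functions are log-concave. In particular, $\gamma(aK+(1-a)K')\ge\gamma(K)^a\gamma(K')^{1-a}$ for convex $K,K'$ and $0<a<1$.

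**(F2)** (Talagrand, 1996a) The squared quadratic Wasserstein distance from a probability measure to $\gamma$ is at most twice its relative entropy. For a closed set $K$ of measure $p>0$, it follows that both $\int\operatorname{dist}(w,K)^2d\gamma$ and $|p^{-1}\int_Kw\,d\gamma|^2$ are at most $2\log(1/p)$.

**(F3)** (John, 1948) Every convex body in $\mathbb R^m$ contains an ellipsoid whose dilation by the factor $m$ about its center contains the body.

**(F4)** (Cameron–Martin formula) Let $(Y,\zeta)$ be jointly Gaussian, with $\zeta$ real and centered. The law of $Y+\operatorname{Cov}(Y,\zeta)$ is the law of $Y$ under the density $\exp(\zeta-\frac12\operatorname{Var}\zeta)$.

**(F5)** (Schoenberg and Lévy) If $N$ is a norm and $N(s-s')$ is the increment variance of a Gaussian field, then $e^{-N}$ is the characteristic function of a symmetric 1-stable law. Consequently $N(s)=\int|s^T\omega|\,\mu(d\omega)$ for a finite measure $\mu$ on the sphere; see Samorodnitsky and Taqqu (1994, Theorem 2.4.3).

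**(F6)** (Talagrand, 1996b; Giné and Guillou, 2002, Theorem 2.1) Let $\mathcal F$ be a measurable, uniformly bounded class of VC type whose variances are at most $\sigma^2$, where $\sigma^2\ge1/n$. With probability at least $1-n^{-2}$,
$$
\sup_{f\in\mathcal F}|(P_n-P)f|\le C\big(\sigma\sqrt{\log n/n}+\log n/n\big).
$$
The constant depends only on the uniform bound and the covering constants.
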